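\documentclass[10pt,a4paper]{article}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Visit}{\textsc{Visit}}
\title{On a motion planning problem:\\ searching one cell in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For $N$ closed semialgebraic obstacles of constant complexity in fixed dimension $D\ge2$, we give a Las Vegas algorithm that decides whether two points are joined by a path avoiding the obstacles, and returns such a path. Its expected time is $O(N^{D-1+\eps})$ for every $\eps>0$, with no general position assumption. For $D\ge4$, the best general bound known to us was Canny's $O(N^D\log N)$. We search the surfaces on which $D-2$ obstacles are touched at once. Each surface carries a hierarchical cutting, refined only where the search arrives. A network of curves joins the surfaces, so the free space never has to be decomposed. A maze whose paths all need $\Omega(N^{D-1})$ arcs shows that the exponent for returning a path is optimal up to $\eps$.
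\end{abstract}

\section{Introduction}\label{sec:intro}
A removal crew is carrying a piano through an old hotel. The hotel has thousands of rooms, and most of their doors are too narrow. The porter offers to draw a plan of the whole building.

``Only the places we can get to,'' says the foreman.

A placement of a system with $D$ degrees of freedom is a point of $\R^D$. Each possible collision forbids a closed set, an \emph{obstacle}. Our input consists of $N$ obstacles
\[
 O_i=\bigcup_a\bigcap_b\{x\in\R^D:p_{iab}(x)\ge0\}
\]
and two points $s,t$ outside them. For each obstacle, the number of polynomials and their degrees are bounded by a constant. We seek a path from $s$ to $t$ that meets no obstacle.

The free space can have $\Theta(N^D)$ components, but only the \emph{cell} containing $s$ matters. Basu~\cite{basu} proved that one cell has complexity $O(N^{D-1+\eps})$. Algorithms of about that cost are known for $D\le3$. Whether one exists for $D\ge4$ is a long-standing question in motion planning~\cite{handbook}. We show that it does.

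\begin{table}[htb]
\centering\small
\caption{Motion planning among $N$ obstacles of constant complexity, for fixed $D$.}
\begin{tabular}{@{}llll@{}}
\toprule
Authors & Year & Dimension & Time\\
\midrule
Canny~\cite{canny,canny93} & 1988, 1993 & any & $O(N^D\log N)$\\
Guibas, Sharir, Sifrony~\cite{gss} & 1989 & $2$ & $O(N^{1+\eps})$\\
Schwarzkopf, Sharir~\cite{schs} & 1997 & $3$ & $O(N^{2+\eps})$ expected\\
Basu, Pollack, Roy~\cite{bpr00} & 2000 & any & $O(N^{D+1})$\\
This paper, Thm.~\ref{thm:main} & 2026 & any & $O(N^{D-1+\eps})$ expected\\
\bottomrule
\end{tabular}
\end{table}

We use a real RAM with arithmetic, comparisons and random integers. A semialgebraic problem of constant size takes constant time on it. Examples are testing a set for emptiness, picking a point in each component, and triangulating a compact set~\cite{bpr}. Algebraic numbers are stored by their descriptions. Constants may depend on $D$, on $\eps$ and on the complexity of one obstacle.

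\begin{theorem}\label{thm:main}
Fix $D\ge2$ and $\eps>0$. A Las Vegas algorithm decides in $O(N^{D-1+\eps})$ expected time whether a path from $s$ to $t$ avoids all $N$ obstacles. If so, it returns one, as a sequence of arcs of constant complexity.
\end{theorem}

\noindent\textit{Why work on surfaces?} Petru\v{c}e\c{n}a~\cite{source} places a unit ball by keeping $D-2$ sites on its boundary and searching the remaining surface with a hierarchical cutting. This avoids sorting $N$ events on each of $N^{D-1}$ curves. We adopt both steps, with obstacles in place of sites. A cutting whose lists have length $N/r$ has about $r^2$ pieces. We will show that, averaged over the surfaces, only about $r$ of them meet the cell of $s$. If we refine only those, a surface costs about $N$ rather than $N^2$. We cannot tell in advance which pieces they are, so the search must discover them as it moves.

\medskip\noindent\textit{Lower bound.} In some instances every path needs $\Omega(N^{D-1})$ arcs (Proposition~\ref{prop:maze}). No hardness hypothesis is involved.

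\section{Sections and vertices of the free space}\label{sec:free}
\subsection{Giving each obstacle a smooth boundary}
The function
\[
 \varphi_i(x)=\prod_a\sum_b\min\{p_{iab}(x),0\}^2
\]
is continuously differentiable, nonnegative, and zero exactly on $O_i$. We may assume that no $p_{iab}$ is the zero polynomial. Replace $O_i$ by the slightly larger set $\{\varphi_i<\delta_i\}$, where $\delta_i>0$ is tiny, and put $S_i=\{\varphi_i=\delta_i\}$. To keep everything bounded, add one more obstacle with $\varphi_0(x)=1/(1+\|x\|^2)$, and work in the closed ball $W=\{\varphi_0\ge\delta_0/2\}$. From now on $N$ includes this obstacle and exceeds a suitable constant.

For an index set $R$, put
\[
 F(R)=\{x\in W:\varphi_i(x)\ge\delta_i\text{ for all }i\in R\},
\]
and let $C(R)$ be the component of $F(R)$ containing $s$. When $R$ contains every index we write $F$ and $C$. Points of $F$ are \emph{free}. They lie in the interior of $W$.

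For an index set $I$, put $X_I=W\cap\bigcap_{i\in I}S_i$. A \emph{face of $I$} is a component of $F\cap X_I$. If $|I|=D-2$, we call $X_I$, or $I$ itself, a \emph{section}. A \emph{vertex} is a point on $D$ of the hypersurfaces $S_i$.

\begin{lemma}[Choice of the thicknesses]\label{lem:generic}
At a constant factor in time, our algorithm can be run as if the $\delta_i$ were real numbers with the following properties.
\begin{enumerate}
\item[(i)] At $s$ and at $t$ we have $\varphi_i>\delta_i$ for all $i$. Moreover, $t\in C$ exactly when a path from $s$ to $t$ avoids the original obstacles.
\item[(ii)] At any point, the gradients of those $\varphi_i$ for which $S_i$ contains the point are linearly independent. At a vertex, none of the polynomials $p_{iab}$ vanishes.
\item[(iii)] If a semialgebraic set $A$ is defined from the input and from thicknesses other than $\delta_j$, then $\delta_j$ is not a local extreme value of $\varphi_j$ on $A$.
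\end{enumerate}
\end{lemma}
The proof is a symbolic perturbation, given in Appendix~\ref{app:generic}. By (ii), no point lies on more than $D$ hypersurfaces, and $\dim X_I\le D-|I|$. Near each of its points, $F\cap X_I$ looks like an intersection of coordinate halfspaces in $\R^{D-|I|}$.

\subsection{How many vertices does a sample leave near the cell?}
Our only deep ingredient is the following bound.

\begin{theorem}[Basu~\cite{basu}]\label{thm:basu}
Consider $m$ algebraic hypersurface patches of constant description complexity in general position in $\R^D$. For every $\eta>0$, the boundary of any one component of the complement of their union has $O(m^{D-1+\eta})$ faces of all dimensions.
\end{theorem}

Let $V(R)$ count the vertices in $C(R)$ whose $D$ indices all belong to $R$. Appendix~\ref{app:basu} checks that Theorem~\ref{thm:basu} applies to our hypersurfaces and gives, for every $R$,
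\begin{equation}\label{eq:basu}
 V(R)=O\bigl((1+|R|)^{D-1+\eta}\bigr).
\end{equation}

A cutting will use the same sample $R$ on every section, including sections whose own indices were not sampled. Let $K(R)$ count the pairs $(I,v)$ in which $I$ is a section, $v\in C(R\cup I)$, and $v$ is a vertex on $X_I$ whose other two indices belong to $R$.

\begin{lemma}[Sampled vertices]\label{lem:count}
If $R$ contains each index independently with probability $p\ge1/N$, then
\[
 \E K(R)=O\bigl(N^{D-2}(pN)^{1+\eta}\bigr).
\]
\end{lemma}
\begin{proof}
For a vertex $v$ with index set $I_v$, let $\pi_v$ be the probability that $v\in C(R\cup I_v)$. This event depends only on $R\setminus I_v$. For $v$ to count in $V(R)$, all $D$ of its indices must also be sampled. For a given pair $(I,v)$ to count in $K(R)$, just two must be. Hence
\[
 \E V(R)=p^D\sum_v\pi_v,\qquad \E K(R)=\binom D2p^2\sum_v\pi_v .
\]
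Since $pN\ge1$, the binomial moments and~\eqref{eq:basu} give $\E V(R)=O((pN)^{D-1+\eta})$. Multiply by $\binom D2p^{2-D}$.
\end{proof}

\section{The Visit algorithm for one section}\label{sec:visit}
Given a free point of a section, we want the part of its face near that point, without constructing the rest of the section.

\subsection{From triangles to a tree of tiles}
Fix a large integer $J$ and put $\rho=\lceil N^{1/J}\rceil$. Give each index an independent uniform rank in $\{1,\ldots,N\}$. Let $R_j$ consist of the indices of rank at most $\rho^j$. Thus $R_J$ contains every index.

Triangulate each section $X_I$. Each of its $O(1)$ triangles is the image of the plane triangle with corners $(0,0),(1,0),(1,1)$ under a semialgebraic homeomorphism of constant complexity. We draw in these plane coordinates. For $k\notin I$, the set $X_I\cap S_k$ appears as a \emph{curve} of constant complexity. The triangles are the \emph{tiles} of level zero, and each has the \emph{list} of all indices outside $I$.

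To \emph{open} a tile of level $j-1$, draw inside it the curves of the listed indices that belong to $R_j$. Cut each curve into $O(1)$ pieces, each an $x$-monotone arc, a vertical segment or a point. The \emph{events} are the corners of the tile, the ends of these pieces, and the points common to two drawn curves. From every event extend vertical walls up and down, as far as the next drawn curve or the boundary of the tile.

The closures of the resulting regions are the \emph{children}, the tiles of level $j$. This is the usual vertical decomposition. A child is a topological disk with one arc above, one below, and two vertical sides, which may be points. It contains an event, and it is determined by its parent and $O(1)$ further indices. Since $J$ is fixed, every tile has constant complexity.

A child is \emph{discarded} if its interior lies in $\{\varphi_k<\delta_k\}$ for some $k$ on the parent's list. Otherwise it is \emph{retained}, and its list consists of the indices whose curves meet the closed child. Tiles of level zero count as retained. Retained tiles of level $J$ are \emph{leaves}. Three facts follow from the construction.
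\begin{enumerate}
\item[(T1)] A retained tile of level $j\ge1$ lies in $F(R_j\cup I)$. Indeed, by induction its interior lies inside no obstacle, and no curve of $R_j$ meets that interior.
\item[(T2)] The leaves of a section have union $F\cap X_I$. They are free by (T1). A free point that lies on no curve and no tile boundary is never discarded. Such points are dense in $F\cap X_I$, and leaves are closed.
\item[(T3)] A point belongs to $O(1)$ tiles. At most two curves pass through it, each with $O(1)$ branches. With the vertical directions and the triangle sides, they leave $O(1)$ sectors around the point. On each level a sector belongs to at most one tile.
\end{enumerate}

Write $L=\rho\log N$.
\begin{lemma}[Short lists]\label{lem:lists}
Every leaf has a list of size $O(1)$. For any fixed $c$, the following holds with probability at least $1-N^{-c}$. Every retained tile of level $j<J$, in every section, has a list of size $O(N\rho^{-j}\log N)$, and $O(L)$ members of that list belong to $R_{j+1}$.
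\end{lemma}
\begin{proof}
Let $k$ be an index other than the $O(1)$ indices that determine a tile. If $S_k$ meets the tile, then $\varphi_k-\delta_k$ takes both signs on it by Lemma~\ref{lem:generic}(iii). The interior of the tile is dense and connected, so $S_k$ meets the interior too. Apart from $O(1)$ entries, the list of a child therefore consists of curves meeting its interior. A leaf has no such curves.

Over all sections and all choices of ranks there are $N^{O(1)}$ possible tiles. Fix one whose interior meets at least $c'N\rho^{-j}\log N$ curves. It can occur at level $j\ge1$ only if $R_j$ misses all of them, which has probability at most $N^{-c'}$. A union bound gives the list sizes. A fixed list of size $O(N\rho^{-j}\log N)$ has $O(L)$ members in $R_{j+1}$ in expectation. Chernoff's inequality and a second union bound finish the proof.
\end{proof}

\subsection{Opening tiles on demand}
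Each section also comes with some \emph{marks}, points of $X_I$ supplied in Section~\ref{sec:join}. A tile stores the marks it contains and passes them to its children when opened. All tiles remain in memory between calls.

\begin{algorithm}[htb]
\caption{\Visit$(I,A)$: report the leaves of section $I$ that meet $A$}
\small
\begin{algorithmic}
\Require A point of $C\cap X_I$, or a leaf of $I$ contained in $C$, denoted by $A$
\State Put the tiles of level zero that meet $A$ on a stack.
\While{the stack is not empty}
 \State Pop a tile $\tau$.
 \If{$\tau$ is a leaf} \State Report $\tau$.
 \Else
  \State Open $\tau$, unless it was opened earlier.
  \State Push its retained children that meet $A$.
 \EndIf
\EndWhile
\end{algorithmic}
\end{algorithm}

A reported leaf is free and connected and meets $C$, so it lies in $C$.

\begin{lemma}[Cost of all visits]\label{lem:visit}
Suppose the sections have $O(N^{D-1})$ marks in total. Make any adaptive sequence of calls with $O(1)$ point calls per mark or reported leaf, and at most one call with each reported leaf. For sufficiently large fixed $J$, the expected total time is $O(N^{D-1+\eps})$.
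\end{lemma}
\begin{proof}
The work is always polynomial in $N$. Taking $c$ large, we may therefore assume the conclusion of Lemma~\ref{lem:lists}. An opened tile then draws $O(L)$ curves and has $O(L^2)$ children.

\emph{Counting tiles.} Let $T_j$ be the number of retained tiles of level $j$, over all sections, that meet $C$. Every tile we open or report is among them. We have $T_0=O(N^{D-2})$.

For $j\ge1$, charge each such tile to an event that it contains. Its parent also meets $C$, and has $O(L)$ events involving at most one drawn curve. Any other event is a vertex $v$ with two indices in $R_j$ besides those of $I$. The tile is connected, lies in $F(R_j\cup I)$ by (T1), and meets $C\subseteq C(R_j\cup I)$. Thus $v\in C(R_j\cup I)$, and the pair $(I,v)$ is counted by $K(R_j)$. By (T3), each event is charged $O(1)$ times. Consequently
\[
 T_j=O\bigl(L\,T_{j-1}+K(R_j)\bigr).
\]
Use Lemma~\ref{lem:count} with $\eta=1/J$ and iterate at most $J$ times:
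\begin{equation}\label{eq:tiles}
 \E T_j=O\bigl(N^{D-2+1/J}\rho^j\log^jN\bigr).
\end{equation}

\emph{Opening them.} We build the children in $O(L^3)$ time and test every listed index against every child. Multiplying~\eqref{eq:tiles} by the list size cancels the factor $\rho^j$. All openings therefore take expected time $O(N^{D-1+1/J}L^3\log^{J+1}N)$. Passing down the marks takes $O(L^2)$ time per mark, by (T3).

\emph{Descending.} Apart from openings, a point call takes $O(L^2)$ time. For calls with leaves, consider the \emph{terminal} tiles created during the whole run, namely the leaves and the discarded children. There are $O(L^2\sum_{j<J}T_j)$ of them, and within a section their interiors are disjoint. Every tile popped in a call with $A$ has a terminal descendant meeting $A$, possibly itself. The call thus costs $O(L^2)$ for each terminal tile meeting $A$.

The number of intersecting pairs of terminal tiles of a section is linear in the number of those tiles. It suffices to check this for one or two triangles, which we may lay out in the plane. Choose a common point for each intersecting pair, and keep each tile with probability $1/2$. By (T3), a given pair is kept, with no third kept tile at its chosen point, with probability bounded below by a constant. Such pairs form a planar graph, so their number is linear.

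Since $\rho^J=O(N)$, the total expected time is $O(N^{D-1+5/J}\log^{J+4}N)$. Take $J>5/\eps$.
\end{proof}

\section{Motion planning in three and higher dimensions}\label{sec:join}
We can now cross a face of a section and step into a neighbouring section along a common edge. These steps alone do not reach everything.

\begin{example}[A floating obstacle]
Let $D=3$, so that the sections are the obstacle boundaries. Put a small ball in the middle of a room. A search along the walls never finds the ball. A segment from the ball to a wall repairs this. For $D=4$ the same difficulty can also occur inside the three-dimensional boundary of an obstacle, so we need such segments in every $X_I$ of dimension greater than two.
\end{example}

\subsection{Laying tracks between the sections}
We process the index sets $I$ with $|I|\le D-3$ in order of size. Initially $s$ and $t$ are marks of $I=\varnothing$, and there are no other marks. If $D=2$, they are the marks of the only section and nothing more is done.

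To process $I$, first add as a mark one point of every component of $X_I\cap S_k$, for each $k\notin I$. Triangulate $X_I$, and use the coordinates of the triangulation. Let $\Gamma_I$ consist of the vertices and edges of the barycentric subdivision, together with one segment for each mark. That segment joins the mark to the barycentre of the simplex containing it in its relative interior.

Within a simplex all these segments and edges start at the barycentre. Sort them by direction and keep only the longest in each direction. The resulting \emph{tracks} cover $\Gamma_I$, apart from isolated vertices, and meet only at barycentres.

The \emph{breakpoints} of $I$ are the barycentres, the marks of $I$, and the ends of the components of $\gamma\cap S_k$, for every track $\gamma$ and every $k\notin I$. Sort the breakpoints along each track. One pass then finds the hypersurfaces through each breakpoint, and determines which breakpoints and intervening arcs are free. Finally, whenever a breakpoint lies on $S_k$ with $k\notin I$, make it a mark of $I\cup\{k\}$.

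The sets of size $i$ have $O(N^{i+1})$ marks and tracks in total. This follows by induction: they have $O(N^{i+2})$ breakpoints, and each breakpoint supplies at most $D$ marks to the next size. The sections therefore receive $O(N^{D-1})$ marks, and the whole construction takes $O(N^{D-1}\log N)$ time. There are at most $D$ rounds, so every mark and track has constant complexity.

The next lemma says that tracks make up for the interior of a face.

\begin{lemma}[Boundary and tracks]\label{lem:mv}
Let $\Phi$ be a face of $I$, where $|I|\le D-3$, and let $B=\bigcup_{k\notin I}S_k$. Then $\Phi\cap(B\cup\Gamma_I)$ is nonempty and connected.
\end{lemma}
\begin{proof}
Let $X$ be the component of $X_I$ containing $\Phi$, and put $\Gamma=\Gamma_I\cap X$. This set is connected and contains the $1$-skeleton of a triangulation of $X$. In particular, $H_1(\Gamma)\to H_1(X)$ is onto.

The set $U=\Phi\setminus B$ is open in $X$, and its frontier lies in $B$. Put $Y=(X\setminus U)\cup\Gamma$. Then $\Phi$ and $Y$ are compact semialgebraic sets with
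\[
 \Phi\cup Y=X,\qquad \Phi\cap Y=\Phi\cap(B\cup\Gamma).
\]
We check that $Y$ is connected. From a point of $X\setminus U$, follow a path in $X$ towards $\Gamma$ and stop on first reaching $B\cup\Gamma$. The path cannot enter $U$ before that. Also $B\cap X\subseteq Y$, and every component of $X\cap S_k$, for $k\notin I$, contains a mark and so meets $\Gamma$. Hence every point of $Y$ is joined to $\Gamma$ within $Y$.

As $X$ is connected, $\Phi\cap Y$ is nonempty. Triangulate the sets simultaneously and consider the Mayer--Vietoris sequence
\[
 H_1(\Phi)\oplus H_1(Y)\longrightarrow H_1(X)\longrightarrow
 \widetilde H_0(\Phi\cap Y)\longrightarrow\widetilde H_0(\Phi)\oplus\widetilde H_0(Y)=0 .
\]
The first map is onto because $\Gamma\subseteq Y$. So the second map is zero, and exactness gives $\widetilde H_0(\Phi\cap Y)=0$.
\end{proof}

\subsection{Searching the cell}
Our search runs on a graph that is never built in full. Its \emph{nodes} are the free breakpoints, the free marks and the leaves. Equal points are one node. A node \emph{belongs to $I$} if it is a breakpoint, mark or leaf of some superset of $I$. There are four kinds of \emph{move}, each with an index set as its label.
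\begin{enumerate}
\item Follow a free arc between consecutive breakpoints on a track of $I$, in either direction. The label is $I$.
\item Pass between a mark of a section $I$ and a leaf of $I$ containing it, in either direction. The label is $I$.
\item Pass from a leaf of a section $I$ to a leaf of $I$ that meets it. The label is $I$.
\item From a leaf $\tau$ of a section $I$, choose $k$ on its list, a component of $\tau\cap S_k$, and $i\in I$. Let $x$ be one fixed point of that component. Pass to a leaf of the section $(I\setminus\{i\})\cup\{k\}$ containing $x$. The label is $I\setminus\{i\}$.
\end{enumerate}
A move is \emph{within $I$} if its label contains $I$. Such a move can be carried out along a path in $F\cap X_I$, so it stays in one face of $I$.

\begin{lemma}[Sufficient moves]\label{lem:moves}
Let $\Phi$ be a face of $I$, where $|I|\le D-2$. The nodes that belong to $I$ and lie in $\Phi$ form a nonempty set, and each can reach every other by moves within $I$.
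\end{lemma}
\begin{proof}
Use downward induction on $|I|$. For a section, (T2) writes the connected set $\Phi$ as a finite union of closed leaves. Moves of kind 3 connect them, and moves of kind 2 attach the marks.

Now let $|I|\le D-3$. The connected set in Lemma~\ref{lem:mv} is a finite union of closed connected \emph{parts}. These are the faces of the sets $I\cup\{k\}$ contained in $\Phi$, and the breakpoints of $I$ and closed track arcs between consecutive breakpoints that lie in $\Phi$. Associate with a face of $I\cup\{k\}$ the nodes in it that belong to $I\cup\{k\}$. Associate with any other part its breakpoints. By induction and moves of kind 1, the nodes of each part are nonempty and mutually reachable. Every node in the statement is associated with some part. It remains to move, in both directions, between any two parts that intersect.

Two track parts intersect only at a breakpoint. Suppose a track arc meets a face of $I\cup\{k\}$. Its interior has no breakpoint, so that interior either misses $S_k$ or lies in $S_k$. In both cases an endpoint lies in the face. This endpoint is a mark of $I\cup\{k\}$, hence a node of both parts. The same holds for a single breakpoint.

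Finally, suppose faces $\Phi'$ of $I\cup\{i\}$ and $\Phi''$ of $I\cup\{k\}$ intersect, with $i\ne k$. Their intersection contains a face of $I\cup\{i,k\}$. If $|I|\le D-4$, that face supplies a common node by induction. If $|I|=D-3$, take a leaf $\tau\subseteq\Phi'$ of $I\cup\{i\}$ meeting $\Phi''$. Then $k$ is on its list. A component of $\tau\cap S_k$ that meets $\Phi''$ is a connected subset of $F\cap X_{I\cup\{k\}}$, so it lies in $\Phi''$. A move of kind 4 with label $I$ now leads from $\tau$ to a leaf in $\Phi''$. Exchanging $i$ and $k$ gives a move back.
\end{proof}

\begin{proof}[Completing the proof of Theorem~\ref{thm:main}]
Lay the tracks, choose the ranks, and run a breadth-first search from $s$. Moves of kind 1 are stored explicitly, as are the marks in each leaf. All other moves are found by \Visit. A mark needs one call for each of the $O(1)$ sections it marks. A leaf needs one call with itself and, by Lemma~\ref{lem:lists}, $O(1)$ point calls.

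The search never leaves $C$, so every call is valid. Lemma~\ref{lem:visit} bounds the expected time by $O(N^{D-1+\eps})$. By Lemma~\ref{lem:moves} with $I=\varnothing$, the search reaches $t$ exactly when $t\in C$. By Lemma~\ref{lem:generic}(i), this answers the original question, whatever the ranks.

To return a path, follow the search tree back from $t$. Consecutive leaves on this route intersect. Each leaf is connected and has constant complexity, so $O(1)$ arcs inside it join the points of entry and exit. The resulting path lies in $F$, which misses every original obstacle.
\end{proof}

\subsection{Listing the faces, and moving a rigid body}
\begin{corollary}[Constructing a single cell]\label{cor:faces}
Let $f_1,\ldots,f_N$ be polynomials of bounded degree whose gradients are linearly independent wherever the corresponding polynomials vanish together. Suppose all $f_i(s)>0$, and the component of $\{f_1\ge0,\ldots,f_N\ge0\}$ containing $s$ is bounded. Its faces of all dimensions and their inclusions can be listed in $O(N^{D-1+\eps})$ expected time.
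\end{corollary}
\begin{proof}
Use $\varphi_i=f_i$ and run the search to completion. By transversality and compactness, small $\delta_i$ change the component by an isotopy that preserves its faces. For $|I|\le D-2$, Lemma~\ref{lem:moves} identifies the faces of $I$ in $C$ with the classes of reached nodes under moves within $I$. Each node and move concerns $O(1)$ sets $I$, and shared nodes give the inclusions.

For an index set of size $D-1$, let $k$ be its largest index and $I$ the rest. Its faces are unions of components of $\tau\cap S_k$, for leaves $\tau$ of $I$. Moves of kind 3 supply the pairs of pieces to test for gluing. Moves of kind 4 give the other faces of sections that contain them. The vertices are found by intersecting each piece with the other curves listed by its leaf.
\end{proof}

\begin{corollary}[The piano movers' problem]
Let a rigid body in $\R^3$ be a union of $m$ tetrahedra, and let the environment be a union of $n$ tetrahedra. A contact-free motion between two placements can be found, or shown not to exist, in $O((mn)^{5+\eps})$ expected time.
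\end{corollary}
\begin{proof}
Represent rotations by unit quaternions. Choose one representative of the start and both representatives of the target. Project the quaternion sphere stereographically from a pole other than these three. This removes a set of codimension three, which does not affect connectivity of an open set. Each pair of tetrahedra gives a closed obstacle of constant complexity in $\R^6$. Apply Theorem~\ref{thm:main} to each target.
\end{proof}

\section{A lower bound from nested mazes}
\begin{proposition}\label{prop:maze}
For fixed $D\ge2$, there are instances with $N$ obstacles in which $t$ is reachable, but every path made of arcs of constant complexity has $\Omega(N^{D-1})$ arcs.
\end{proposition}
\begin{proof}
Let $m\ge3$ be odd. Start with the corridor $Z_1=(0,1)$ and its ends $A_1=(0,1/3)$ and $B_1=(2/3,1)$. Obtain $Z_{k+1}$ from $Z_k\times(0,m)$ by inserting a wall at $x_{k+1}=i$ for $i=1,\ldots,m-1$. The wall has a door over $B_k$ if $i$ is odd, and over $A_k$ if $i$ is even. The new ends are
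\[
 A_{k+1}=A_k\times(0,1),\qquad B_{k+1}=B_k\times(m-1,m).
\]
By induction $Z_k$ is connected and its ends are open boxes. Each wall, extended over the later coordinates, is a hyperplane minus a relatively open box. So $Z_D$ is the complement of $N=O(m)$ closed obstacles of constant complexity.

A path between the ends of $Z_{k+1}$ uses the doors in order. Its projection therefore travels between the ends of $Z_k$ at least $m$ times. A path from $A_D$ to $B_D$ must cross $x_1=1/2$ at least $m^{D-1}$ times, and one arc accounts for $O(1)$ crossings.
\end{proof}
This bound concerns the size of the output. It does not show that the decision alone needs $N^{D-1}$ time.

\section{Related work and conclusions}
\subsection{Roadmaps, single cells and cuttings}
Schwartz and Sharir~\cite{ss} gave the first general algorithm that is polynomial for fixed $D$. The roadmaps of Canny~\cite{canny,canny93} and of Basu, Pollack and Roy~\cite{bpr00} cover every component of the free space, so their size can be of order $N^D$. Our tracks follow their idea of linking a curve on one stratum to curves on the strata it meets. Those algorithms also control the dependence on $D$ and on the degrees, which we do not attempt.

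The single-cell bound is due to Halperin and Sharir~\cite{hs} for $D=3$ and to Basu~\cite{basu} in general. Schwarzkopf and Sharir~\cite{schs} obtained the matching algorithm for $D=3$ by bounding the vertical decomposition of the cell. They use the lazy incremental construction of de Berg, Dobrindt and Schwarzkopf~\cite{bds}, which needs such a decomposition. We know of no comparable decomposition bound for $D\ge4$. Our algorithm decomposes only surfaces.

Savings over $N^D$ were known for special systems. Koltun~\cite{koltun} moves a segment in space, with five degrees of freedom, in $O(N^{4+\eps})$ time. This nearly matches a lower bound of Ke and O'Rourke~\cite{ko}. Aronov et al.~\cite{multi} save one or two powers of $N$ for two or three independent robots.

The closest method is that of Agarwal, Aronov and Sharir~\cite{aas}. They compute the vertices, edges and two-dimensional faces of a lower envelope by fixing all but two dimensions and sampling in the plane. Membership in an envelope can be tested pointwise, so their planar problems are independent. Membership in one cell depends on distant obstacles, and our planar searches must therefore call one another.

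We took the combination of sections, stopped walls and inherited lists from Petru\v{c}e\c{n}a~\cite{source}. The recurrence for $T_j$ follows the hierarchical cuttings of Chazelle~\cite{chazelle} used there, with only the vertices near $C$ being charged. Lemma~\ref{lem:count} and the count of tile contacts are arguments in the style of Clarkson and Shor~\cite{cs}. Building a structure only where queries arrive is the deferred data structuring of Karp, Motwani and Raghavan~\cite{kmr}.

\subsection{Concluding remarks}
Can the algorithm be made deterministic? Lemma~\ref{lem:count} averages a quantity that depends on connectivity, and we do not know how to select a good sample in advance. We also keep every opened tile, so our memory bound is the same as our time bound. Finally, the paths considered here avoid contact. Motions that must slide along an obstacle are not covered.

\appendix
\section{Choosing the thicknesses}\label{app:generic}
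\begin{proof}[Proof of Lemma~\ref{lem:generic}]
Run the algorithm with positive infinitesimals $\delta_0\gg\delta_1\gg\cdots$. Every object it constructs has a description of constant size involving $O(1)$ of them. Each branch tests the sign of a polynomial of constant size in those variables. The dominant nonzero monomial gives the sign in constant time.

Let $\mathbb K$ be the field generated by the input numbers. Over all choices of ranks, finitely many polynomials are tested. Choose real values $\delta_0,\delta_1,\ldots$ in turn, each small enough to preserve these signs and transcendental over $\mathbb K$ and the earlier values. The run with these values takes the same branches.

If a path from $s$ to $t$ avoids the obstacles, fix one. Choose each $\delta_i$ below the minimum of $\varphi_i$ on that path and at $s$ and $t$. The path then lies in $F$. Conversely, $F$ misses the original obstacles. This proves (i).

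For an index set $I$, the semialgebraic Sard theorem says that the critical values of the map $(\varphi_i)_{i\in I}$ form a set of dimension less than $|I|$. That set is defined over $\mathbb K$, so it lies in the zero set of a nonzero polynomial over $\mathbb K$. It therefore misses $(\delta_i)_{i\in I}$. When $|I|=D$, the same applies to the image of the zero set of any $p_{iab}$. This proves (ii).

A semialgebraic function has finitely many local extreme values. Each is algebraic over any field over which the function and its domain are defined. Since $\delta_j$ is transcendental over $\mathbb K$ and the other thicknesses, (iii) follows.

The returned arcs are described in terms of the $\delta_i$. To obtain real values, record the tests actually made and choose the $\delta_i$ successively, using Cauchy's bound on nonzero roots. These tests certify that the arcs are free and join up, so no transcendence is needed for the output.
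\end{proof}

\section{Applying the single-cell bound}\label{app:basu}
We derive~\eqref{eq:basu}. By Lemma~\ref{lem:generic}(ii), the set $\{\varphi_i\ge\delta_i\text{ for all }i\in R\}$ is a manifold with corners. Hence every vertex counted by $V(R)$ is on the boundary of the component containing $s$ of the complement of $\bigcup_{i\in R}S_i$. For each such vertex, fix a path from $s$ within that component to a point in the free orthant close to the vertex.

Split each $S_i$ according to the signs of its polynomials $p_{iab}$, and clip the closed pieces to a large ball. This gives $O(|R|)$ compact algebraic patches of constant complexity. Again by Lemma~\ref{lem:generic}(ii), each vertex is a transversal intersection of $D$ patches at interior points, and no other patch contains it.

Perturb the patches slightly into general position. Each of the finitely many vertices persists, and the fixed paths still avoid the patches. So all these vertices lie on the boundary of one cell of the perturbed arrangement. Theorem~\ref{thm:basu} now gives~\eqref{eq:basu}.

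\section*{Glossary of geometric terms}
{\small
\noindent\textbf{Cell; face.} The cell $C$ is the component of the free space containing $s$. A face of $I$ is a component of the free points that touch all obstacles of $I$.

\noindent\textbf{Section; vertex.} A section is the surface on which $D-2$ chosen obstacles are touched. A vertex touches $D$ obstacles.

\noindent\textbf{Tile; leaf.} A tile is a closed piece of the cutting of a section. A leaf is a retained tile of the last level, and is entirely free.

\noindent\textbf{Track; mark.} A track is an auxiliary arc in some $X_I$ of dimension greater than two. A mark is a point that must be attached to the tracks or leaves of its index set.\par}

\section*{Use of generative AI}
This paper was written by an AI system. The algorithm has not been implemented, and the proofs have not been checked by a proof assistant.

\end{document}
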